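\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{question}[theo]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\td}{\operatorname{td}}

\begin{document}
\title{The Beauville--Voisin conjecture and multiplicative decompositions for hyper-K\"ahler fourfolds of $K3^{[2]}$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
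Let $X$ be any projective hyper-K\"ahler fourfold deformation equivalent to the Hilbert square of a $K3$ surface. We prove that the subring of its Chow ring generated by divisors and Chern classes injects into cohomology, and that $X$ has a multiplicative Chow--K\"unneth decomposition. These conjectures of Beauville, Voisin and Shen--Vial were known for Hilbert squares and for some explicit families. We deduce both from a Fujiki relation valid modulo rational equivalence. To obtain it, we attach to $X$ an O'Grady tenfold. Rational curves on the tenfold impose a differential equation on a generating series of cycles on the powers of $X$, and this equation forces the series to be a polynomial.
\end{abstract}

We work over $\C$, and Chow groups have rational coefficients. Our starting point is the following result of \cite{BV}.

\begin{theo}[Beauville--Voisin 2004]
A projective $K3$ surface $S$ carries a $0$-cycle $o$ of degree $1$ such that $c_2(S)$ and all products of two divisors are multiples of $o$. The small diagonal of $S^3$ is a polynomial in the big diagonals and the pull-backs of $o$.
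\end{theo}

Voisin showed in \cite{V12} that the last assertion makes Deligne's decomposition theorem multiplicative for families of $K3$ surfaces, after shrinking the base. Behind both results lies Beauville's proposal \cite{Be} that the Bloch--Beilinson filtration of a hyper-K\"ahler variety should split. Two conjectures make this precise without reference to the filtration.

\begin{conj}[Beauville \cite{Be}, Voisin \cite{V08}]\label{cBV}
On a projective hyper-K\"ahler variety $X$, the subring of $CH(X)$ generated by divisors and Chern classes injects into cohomology.
\end{conj}

\begin{conj}[Shen--Vial \cite{SV}]\label{cMCK}
Such an $X$ has a multiplicative Chow--K\"unneth decomposition. That is, the K\"unneth projectors lift to orthogonal projectors $\pi^i$ with sum $\Delta_X$, and the small diagonal $\delta$ satisfies $\pi^k\circ\delta\circ(\pi^i\otimes\pi^j)=0$ for $k\neq i+j$.
\end{conj}

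Conjecture \ref{cBV} is known for Hilbert schemes of few points on a $K3$ surface and for varieties of lines of cubic fourfolds \cite{V08}, for generalized Kummer varieties \cite{Fu}, and for double EPW sextics \cite{Fe,La}. Rie\ss\ \cite{Ri} treated divisors in the presence of an isotropic class, and further special families are studied in \cite{Ak,Maz}. Conjecture \ref{cMCK} is known for Hilbert schemes and for varieties of lines \cite{SV,Vi,FLV}. These arguments use an underlying surface, a Lagrangian fibration or a projective model. Polarized fourfolds of $K3^{[2]}$ type form infinitely many $20$-dimensional families, and none of these tools is available for the very general member of a family of large degree. Recent work on the whole deformation type \cite{MSY} concerns homological motives.

Our main result has no restriction on the degree or the Picard number.

\begin{theo}\label{main}
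Conjectures \ref{cBV} and \ref{cMCK} hold for every projective hyper-K\"ahler fourfold of $K3^{[2]}$ type.
\end{theo}

We deduce it from explicit formulas. Subscripts denote pull-backs from the factors of a product, and $\int_0$ is the push-forward which forgets the factor numbered $0$. Let $q$ be the Beauville--Bogomolov form and $q^{-1}\in H^2(X)\otimes H^2(X)$ its inverse.

\begin{theo}\label{fujiki}
Let $X$ be as in Theorem \ref{main}. There is a symmetric cycle $L\in CH^2(X\times X)$ of class $q^{-1}$ with the following properties, where $l=L|_\Delta$.

{\rm (i)} In $CH(X^k)$,
\[
\int_0L_{01}\cdots L_{0k}=
\begin{cases}L_{12}L_{34}+L_{13}L_{24}+L_{14}L_{23}&\text{if }k=4,\\0&\text{if }k\ne4.\end{cases}
\]

{\rm (ii)} $c_2(X)=\frac65\,l$ in $CH^2(X)$.

{\rm (iii)} In $CH^4(X\times X)$,
\begin{equation}\label{quad}
\Delta=\tfrac1{575}\,l_1^2+\tfrac1{25}\,l_1L+\bigl(\tfrac12L^2-\tfrac1{50}\,l_1l_2\bigr)+\tfrac1{25}\,Ll_2+\tfrac1{575}\,l_2^2.
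\end{equation}
\end{theo}

Statement (i) lifts the Fujiki relation $\int\alpha^4=3q(\alpha)^2$. Statement (iii) is the quadratic equation conjectured in \cite{SV}, on which the Fourier transform of Shen and Vial rests. Another consequence is O'Grady's conjecture on modified diagonals \cite{OG14} for this deformation type.

\begin{coro}\label{moddiag}
The modified small diagonal $\Gamma^5(X;l^2/575)$ vanishes in $CH(X^5)$.
\end{coro}

As in \cite{SV}, the cycle $L$ comes from Markman's twisted sheaf on $X\times X$ \cite{M20}. In Section \ref{s1} we compute some direct images of its tensor powers on a Hilbert square. The answers are rigid, so they deform, and they will give (i) for $k\le4$. The difficulty is (i) for $k>4$, whose analogue for a $K3$ surface is the decomposition of the small diagonal.

To reach it, we construct in Section \ref{s2} an O'Grady tenfold $Y$ with a divisor ruled over $\Sym^2X$, together with a cycle on $Y\times X$ extending $L$. The gain is that $Y$ has two independent divisor classes even when $X$ has only one. In Section \ref{s3} we use rational curves to show that certain push-forwards from $Y$ are invariant under the orthogonal group of this plane. In Section \ref{s4} this invariance becomes a differential equation, which proves Theorem \ref{fujiki}. Section \ref{s5} derives the consequences. Finite-dimensionality of motives is neither used nor proved.

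\section{Markman's complex on a Hilbert square}\label{s1}

Let $S$ be a projective $K3$ surface, $X_0=S^{[2]}$, and $\cI=(I_x)_{x\in X_0}$ the universal ideal sheaf. Taking $\RHom$ along $S$, put
\[
U=\RHom(\cI_1,\cI_2)[1]\in D^b(X_0\times X_0).
\]
This complex has amplitude $[-1,1]$. It is a bundle of rank $2$ off the diagonal, and $\cH^1(U)=\cO_\Delta$ (see \cite{M02}). By Serre duality, its transpose $U^t$ is isomorphic to $U^\vee$.

We twist $\cI$ by a square root of a line bundle on $X_0$ so as to make $\det U$ trivial. Thus $\cI$ and $U$ live on a $\mu_2$-gerbe, with weight one in each factor $X_0$. We omit the gerbe from the notation, as it does not affect rational Chow groups.

Let $F(G)=\RHom(\cI,G)$ for $G\in D^b(S)$, so that $F(I_x)=U|_{X_0\times x}[-1]$. By the theorem of Addington \cite{Ad} and Markman--Mehrotra \cite{MM}, the composite of $F$ with its right adjoint is $\mathrm{id}\oplus[-2]$. Hence we have, also in families,
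\begin{equation}\label{add}
\RHom(FG,FG')\cong\RHom(G,G')\oplus\RHom(G,G')[-2].
\end{equation}

Let $\iota(G)=T_{\cO}(G^\vee)$, where $T_\cO$ is the spherical twist in $\cO_S$. There is a triangle $\cO_S\to I_x^\vee\to\omega_x[-1]$, and $H^1(I_x^\vee)$ is spanned by a generator of $\omega_x$. Therefore $\iota(I_x)\cong I_x$. In the family, $\iota(\cI)$ and $\cI$ differ by a line bundle on $X_0$. Its square is trivial because $\det U$ is, so $\iota(\cI)\cong\cI$.

\begin{lemm}\label{two}
{\rm (i)} $U\cong U^t\cong U^\vee$.

{\rm (ii)} If $p$ forgets the factor $0$, then $Rp_*(U_{01}\otimes U_{02})\cong U_{12}[-1]\oplus U_{12}[-3]$.

{\rm (iii)} For $r\ge1$, the complex $U_{12}\otimes U_{23}\otimes\cdots\otimes U_{r1}$ on $X_0^r$ has hypercohomology only in degrees congruent to $r$ modulo $2$.
\end{lemm}
\begin{proof}
The anti-equivalence $\iota$ gives $U\cong U^t$, whence (i). Then (ii) is (\ref{add}). By (ii), it suffices to prove (iii) for $r=1$. The cohomology sheaves of $U|_\Delta$ are $\cO,\Omega^1,\cO$ in degrees $-1,0,1$, and $X_0$ has no odd cohomology.
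\end{proof}

The next result comes from an equivalence between $D^b(X_0)$ and the symmetric square of $D^b(S)$. Equivalences of this kind for varieties of lines were conjectured by Galkin and studied in \cite{BH,KS}. We need one with a specific kernel.

\begin{prop}\label{four}
There is a triangle $U_{12}\to\Psi_{12}\to U_{01}\otimes U_{02}\to U_{12}[1]$ on $X_0^3$ such that
\[
Rp_*R\cH om(\Psi_{12},\Psi_{34})\cong(U_{13}\otimes U_{24}\oplus U_{14}\otimes U_{23})[-2].
\]
\end{prop}
\begin{proof}
Let $\mathcal D$ be the $\mathfrak S_2$-equivariant derived category of $S\times S$. It is equivalent to $D^b(S^{[2]})$ by \cite{BKR}, so it is indecomposable with Serre functor $[4]$. Put $N_x=I_x\boxtimes I_x$, and let $J$ be the ideal of the diagonal of $S\times S$. As $J[1]$ is the kernel of $T_\cO$, we have, forgetting the group,
\begin{equation}\label{J}
\Ext^i(G\boxtimes G',J)=\Ext^{i-1}(G',\iota G),\qquad \Ext^*(J,J)=HH^*(S).
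\end{equation}

Thus $\Ext^i(N_x,J)$ has dimension $1,4,1$ for $i=1,2,3$. Since $[J]=[\cO]-[\cO_\Delta]$, the supertrace of the involution on this space is
$\chi(I_x^\vee)-\chi(\psi^2I_x^\vee)=6$, where $\psi^2$ is the Adams operation. After twisting $J$ by the sign character, the invariants are therefore exactly the two lines in degrees $1$ and $3$. The space $\Ext^*(J,J)$ has dimension $1,22,1$ in degrees $0,2,4$, and the supertrace is $2-2-2+(2-20+2)=-18$. So its invariants are one line in each of these degrees.

Now take Ext groups in $\mathcal D$. Choose generators $u_x\in\Ext^1(N_x,J)$ and $v_x\in\Ext^1(J,N_x)$. For $x\ne y$, the space $\Ext^*(N_x,N_y)=\bigwedge^2\Ext^1(I_x,I_y)[-2]$ is a line in degree $2$. We make two observations.

(a) The invariant class in $H^2(\cO_{S\times S})$ acts nontrivially on $u_x$. Indeed, by (\ref{J}), the class coming from the second factor does so, and $\Ext^3(N_x,J)$ is invariant. By duality the invariant class acts nontrivially on $v_x$ too.

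(b) For $x\ne y$ we have $v_yu_x\ne0$. Indeed, for $a,b\in\Ext^1(I_y,I_x)$, the class $u_x\circ(a\boxtimes b)$ corresponds under (\ref{J}) to $\pm\iota(a)\circ b$. This is nonzero for suitable $a,b$ by Serre duality on $S$. Averaging over $\mathfrak S_2$ and pairing with $v_y$ gives the claim.

Define $K_x$ by the triangle $N_x\to K_x\to J\xrightarrow{v_x}N_x[1]$. It has no negative self-extensions, and it is simple as $v_x\neq0$. Let $x\ne y$. By (a), $\Ext^*(J,K_y)$ reduces to $\Ext^4(J,J)$. By (b), $\Ext^*(N_x,K_y)$ reduces to $\Ext^3(N_x,J)$. The connecting map between these two lines is composition with $v_x$, which is bijective by Serre duality. Hence $\Ext^*(K_x,K_y)=0$.

By (\ref{J}) and $\iota\cI\cong\cI$, the lines $\C v_x$ form a trivial bundle, so the $K_x$ form a family over $X_0$. By the criteria of Bondal--Orlov and Bridgeland \cite{Br}, this family defines an equivalence $D^b(X_0)\to\mathcal D$, with inverse $\RHom(K,-)$. Put
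\[
A_{12}=\cI_1\boxtimes\cI_2\oplus\cI_2\boxtimes\cI_1,\qquad \Psi_{12}=\RHom(K,A_{12})[2].
\]
We have $\RHom(N,A_{12})=U_{01}\otimes U_{02}[-2]$ and $\RHom(J,A_{12})=U_{12}[-2]$, which gives the triangle. The right side of the asserted isomorphism is $\RHom(A_{12},A_{34})$.
\end{proof}

\section{Deformation to a very general fourfold}\label{s2}

\subsection{The special fiber}

Assume $\Pic S=\mathbb ZH$, and let $M$ be the moduli space of semistable sheaves on $S$ with Mukai vector $2(1,0,-1)$. We recall the following facts from \cite{OG99,LS}.

The singular locus of $M$ is $\Sym^2X_0$, which parameterizes the sheaves $I_x\oplus I_y$. Its blow-up $Y_0$ is a hyper-K\"ahler tenfold, with irreducible exceptional divisor $\Sigma_0$. The inverse image $\Omega\subset Y_0$ of the diagonal has codimension $3$. Near $I_x\oplus I_y$ with $x\neq y$, the moduli stack is \'etale locally
\begin{equation}\label{local}
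\bigl[\{a_1b_1+a_2b_2=0\}/\mathbb G_m\bigr]\times\mathbb A^8
\end{equation}
up to scalar automorphisms, where the $a_i$ and $b_i$ have weights $1$ and $-1$.

Determinant line bundles identify $\Pic(M)_\Q$ with $\Pic(X_0)_\Q=\Q H\oplus\Q\delta$, where $q(\delta)=-2$. A class $D$ restricts to $D_1+D_2$ on $X_0\times X_0$.

\begin{lemm}\label{ample}
Every component of the moduli space of polarized fourfolds of $K3^{[2]}$ type contains a pair $(X_0,h)$ as above, with $h$ ample on $M$ as well.
\end{lemm}
\begin{proof}
A component is determined by $d=q(h)$ and the divisibility $a\in\{1,2\}$ of $h$ \cite{GHS}. Take $h=aH-b\delta$ with $b$ large and prime to $a$, and $H^2=2e$ where $ea^2-b^2=d/2$.

The class $H-\epsilon\delta$ is ample on $X_0$ and on $M$ for small $\epsilon>0$. Wall divisors on $X_0$ and $Y_0$ have bounded square (for $Y_0$ see \cite{MO}). So a wall separating $h$ from $H-\epsilon\delta$, or containing $h$, is orthogonal to a class $sH-t\delta$ with positive integers $s,t$ satisfying
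\[
0<t^2-es^2\le C,\qquad eas\le bt,
\]
where $C$ is an absolute constant. These inequalities give $es^2d/2\le Cb^2<Cea^2$, so $s$ is bounded. Then $(at)^2-(sb)^2=a^2(t^2-es^2)+s^2d/2$ is positive and bounded. This is impossible for large $b$.
\end{proof}

Fix such a pair. Let $X_R$ be its universal deformation over a power series ring $R$ in $20$ variables, with maximal ideal $\mathfrak m$. The $\mu_2$-gerbe extends uniquely to $X_R$. Let $X$ be the geometric generic fiber, which has Picard number one. We view $X$ as a complex variety by identifying $\overline{\operatorname{Frac}R}$ with $\C$ over a countable field of definition of the special fiber.

Let $\cM$ be the algebraic space over $R$ of simple twisted perfect complexes on $X_R$ without negative self-extensions. We use the existence, obstruction and algebraization theorems of Lieblich \cite{Li}. They apply to twisted complexes after pull-back to a Severi--Brauer scheme. By (\ref{add}), $F$ maps the moduli space of simple sheaves on $S$ isomorphically onto an open subspace of the special fiber $\cM_0$.

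\subsection{Deforming the complex}

That $U$ deforms is due to Markman \cite{M20}, see also \cite{MM}. We prove the form we need.

\begin{prop}\label{defU}
The complex $U$ extends to $X_R\times_RX_R$ with trivial determinant. Near the diagonal it has the form $\cO\to\cO^4\to\cO$, and the entries of either differential generate the ideal of the diagonal. Lemma \ref{two}{\rm (i), (ii)} and Proposition \ref{four} remain true over $R$.
\end{prop}
\begin{proof}
We first show that $\cM$ is smooth over $R$ at $E=F(I_x)$. The obstruction space $\Ext^2(E,E)$ has dimension $2$ by (\ref{add}). Restriction to the derived fiber $\RHom(I_x,I_x)$ of $E$ at $x$ is nonzero on the image of $\Ext^2(I_x,I_x)$. Its kernel is therefore the line $H^2(\cO)\cdot\mathrm{id}$, on which the trace is injective. So it suffices to show that an obstruction class has zero trace and vanishes near $x$.

Its trace is the obstruction to lifting the determinant, which is a trivial bundle. Near $x$, a deformation of $E$ over an Artin ring is a complex $\cO\to\cO^4\to\cO$. The entries of the second differential are relative coordinates $z=(z_1,\dots,z_4)$. The first differential is a syzygy between them, hence equals $Az$ with $A$ skew-symmetric. Lifting $z$ and $A$ lifts the complex locally. This proves smoothness.

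The completion of $\cM$ along $X_0$ is thus a smooth formal deformation of $X_0$. By the local description, the support of the top cohomology sheaf of the universal complex is the graph of an isomorphism with the completion of $X_R$. Trivializing the determinant gives a $\mu_2$-gerbe which extends the given one. We obtain a formal extension of $U$, and it algebraizes. The matrix $A$ is invertible, since $U\cong U^\vee$ on the special fiber.

A morphism $E_0\to E_0'$ between the special fibers of two perfect complexes lifts whenever $\Ext^1(E_0,E'_0)=0$. By Lemma \ref{two}(iii) this applies to the isomorphisms in Lemma \ref{two}, to the morphism $U_{01}\otimes U_{02}\to U_{12}[1]$, and then to the isomorphism in Proposition \ref{four}.
\end{proof}

On $X\times X$, put $\kappa=\operatorname{ch}(U)$ and $\Lambda=c_2(U)$. Both are symmetric.

\begin{coro}\label{kappa}
We have $\Lambda|_\Delta=c_2(X)$, and the cohomology class of $\Lambda$ is $q^{-1}+\frac1{12}(c_2(X)_1+c_2(X)_2)$. Moreover,
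\begin{gather}
\kappa=2-\Lambda+\tfrac1{12}(\Lambda^2-2\Delta)+\tfrac1{360}(3\Lambda\Delta-\Lambda^3)+(\text{codimension }8),\label{ch}\\
\int_0\kappa_{01}\kappa_{02}\td_0=-2\kappa_{12},\label{k2}\\
\int_0\kappa_{01}\kappa_{02}\kappa_{03}\kappa_{04}\td_0=\kappa_{12}\kappa_{34}+\kappa_{13}\kappa_{24}+\kappa_{14}\kappa_{23}.\label{k4}
\end{gather}
\end{coro}
\begin{proof}
The first formula holds because $U|_\Delta$ has cohomology sheaves $\cO,\Omega^1,\cO$. The $(2,2)$ K\"unneth component of $\Lambda$ is $q^{-1}$, because Mukai's map $(1,0,-1)^\perp\to H^2(X_0)$ is an isometry. The other components follow from symmetry and $q^{-1}|_\Delta=\frac56[c_2(X)]$.

We now follow \cite{M02}. Let $b$ be the blow-up of the diagonal, with exceptional divisor $E$. The local form of $U$ gives $[b^*U]=[V]+[\cO_E(E)]-[\cO_E]$, where $V$ is a bundle of rank $2$ with $c_1(V)=0$. Hence $b^*c(U)=(1+c_2(V))(1-E^2)$. Since $b_*E^2=0$ and $b_*E^4=-\Delta$, we get $c(U)=1+\Lambda+\Delta$, which yields (\ref{ch}).

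Riemann--Roch and Proposition \ref{defU} give (\ref{k2}) and
\[
\int_0(\kappa_{01}\kappa_{02}+\kappa_{12})(\kappa_{03}\kappa_{04}+\kappa_{34})\td_0=\kappa_{13}\kappa_{24}+\kappa_{14}\kappa_{23}.
\]
Expanding this with (\ref{k2}) and $\chi(\cO_X)=3$ gives (\ref{k4}).
\end{proof}

\subsection{Deforming O'Grady's tenfold}

\begin{prop}\label{tenfold}
There are a projective variety $Y$ of OG10 type, a class $h_Y\in\Pic(Y)_\Q$, a prime divisor $\Sigma\subset Y$, a cycle $\widetilde\Lambda\in CH^2(Y\times X)$, and a smooth projective variety $\widehat\Sigma$ with morphisms $j:\widehat\Sigma\to Y$ and $\varphi:\widehat\Sigma\to X\times X$, such that $j_*[\widehat\Sigma]=2\Sigma$ and:

{\rm (i)} $j^*h_Y=\varphi^*(h_1+h_2)$. The classes $h_Y$ and $\Sigma$ are orthogonal, and span a nondegenerate plane containing an ample class.

{\rm (ii)} $\varphi_*(j^*\Sigma^k)$ equals $0,\,-2,\,0,\,8\Lambda$ for $k=0,1,2,3$.

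{\rm (iii)} For general $w\in\widehat\Sigma$ with $\varphi(w)=(x,x')$, we have $\widetilde\Lambda_*(j(w))=\Lambda_*(x)+\Lambda_*(x')$.
\end{prop}
\begin{proof}
Let $\cN_0\subset\cM_0$ be the smooth open subspace parameterizing the $F(G)$, where $G$ is either a stable sheaf in $M$ or a nonsplit extension of $I_x$ by $I_y$ with $x\ne y$. In (\ref{local}) it is the union of the open sets $\{a\neq0\}$ and $\{b\ne0\}$, each of which is $T^*\mathbb P^1\times\mathbb A^8$. So there is an \'etale surjection $\cN_0\to Y_0\setminus\Omega$, bijective off $\Sigma_0$ and of degree $2$ over $\Sigma_0$. A subscript $n$ will denote a thickening over $R/\mathfrak m^{n+1}$.

Put $B=X_R\times_RX_R\setminus\Delta$. By Proposition \ref{defU}, the groups $\Ext^1(U|_{X\times x},U|_{X\times y})$ form the bundle $U|_B$. The universal extension defines a morphism from the conic bundle $\Sigma'=\mathbb P(U|_B)$ to $\cM$. On the special fiber it is the embedding of the divisor of extensions in $\cN_0$.

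\medskip\noindent\emph{Step 1: $\cM$ is smooth over $R$ along $\cN_0$.}
Suppose that $\cN_n$ is smooth. Lift its affine \'etale charts smoothly to the next order, which is possible uniquely up to isomorphism. The obstructions to lifting the universal complex glue to a section over $\cN_0$ of
$\mathcal Ext^2(FG,FG)\otimes\mathfrak m^{n+1}/\mathfrak m^{n+2}$.
This bundle is trivial by (\ref{add}). Functions on $\cN_0$ are constant, since $M$ is normal and projective. So the section is constant.

Its value at a point is the obstruction to lifting any $R/\mathfrak m^{n+1}$-point through that point. There are $R$-points through the points of $\Sigma'_0$, so the section vanishes. Hence $\cN_{n+1}$ is smooth.

\medskip\noindent\emph{Step 2: construction of $Y_R$.}
Let $V=T^*\mathbb P^1\times\mathbb A^8$, with exceptional divisor $D$. We have $H^1(V,T_V(-\log D))=0$, and every vector field on $V\setminus D$ extends to a section of $T_V(-\log D)$. The same holds after affine \'etale base change on the contraction of $V$.

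By the first property, each of the two local sheets of $(\cN_n,\Sigma'_n)$ is a trivial deformation. The gluing of the two sheets off $\Sigma_n'$ is then the exponential of a vector field. By the second property it extends, uniquely, to an isomorphism between the sheets. Therefore $(\cN_n,\Sigma'_n)$ descends to a deformation of the pair $(Y_0\setminus\Omega,\Sigma_0\setminus\Omega)$. Since $\Omega$ has codimension $3$, direct image extends this to a deformation $Y_n$ of $Y_0$ with a flat divisor $\Sigma_n$.

The involution of $\Sigma'_n$ over $\Sigma_n$ induces an automorphism of $B_n$ which lifts the exchange of factors. It equals this exchange, as $B_0$ has no vector fields. So we have a morphism $\Sigma_n\setminus\Omega\to\Sym^2X_n$. It extends the morphism $\Sigma_0\to\Sym^2X_0$ across $\Omega$, because $\Sigma_n$ is Cohen--Macaulay and $\Omega$ has codimension $2$ in it.

The pull-back to $Y_0$ of a multiple of $h\in\Pic(M)_\Q$ lifts to every $Y_n$. Indeed, $H^2(\cO_{Y_0})$ injects into $H^2(\cO_{\Sigma'_0})=H^2(\cO_{X_0\times X_0})$. On $\Sigma'_n$, lifts of line bundles are unique since $H^1(\cO_{\Sigma_0'})=0$, and $h_1+h_2$ does lift. Call the lifted class $h_Y$.

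By Lemma \ref{ample}, $h_Y-\epsilon\Sigma$ is ample for small $\epsilon>0$. Grothendieck's existence theorem now gives a smooth projective $Y_R$, a divisor $\Sigma_R$, and a morphism $\Sigma_R\to\Sym^2X_R$. Let $Y$ and $\Sigma$ be the geometric generic fibers, and let $\widehat\Sigma$ be a desingularization of the component of $\Sigma\times_{\Sym^2X}(X\times X)$ dominating $\Sigma$. Then (i) holds, since it holds on the special fiber.

\medskip\noindent\emph{Step 3: algebraization.}
We use the following fact. Let $V$ be smooth and projective over $R$, and let $V_0^\circ\subset V_0$ be open with complement of codimension at least $3$. Then a meromorphic function on the completion of $V$ along $V_0^\circ$ is a rational function on $V$. Indeed, its ideal of denominators is invertible, so it is a quotient of two sections of a formal line bundle. The bundle and its sections extend over $V_0$, because removing a closed set of codimension $\ge3$ from a smooth affine scheme changes neither $H^0(\cO)$ nor $H^1(\cO)$. They then algebraize.

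Apply this first to $X_R\times_RX_R$. Near $B_0$, the pull-back of $\Sigma_R$ is a smooth conic bundle, formally isomorphic to $\mathbb P(U)$. Its rank $3$ bundle of vertical vector fields is formally isomorphic to $\mathcal End_0\,U$. The matrix entries of this isomorphism are rational functions, so it is algebraic near $B_0$. The complement of a neighborhood of $B_0$ has codimension at least $4$ in the generic fiber, so it can be ignored in (ii). Over that neighborhood, adjunction shows that $j^*\Sigma$ is the relative canonical class $K$. We have $K^2=-\varphi^*c_2(\mathcal End_0\,U)=-4\varphi^*\Lambda$ and $\varphi_*K=-2$. This proves (ii).

Now apply the fact to $Y_R$. Let $\cN\subset\cM$ be a smooth connected neighborhood of $\cN_0$. A rational function on $\cN$ descends to a meromorphic function on the completion of $Y_R$ along $Y_0\setminus\Omega$. We obtain a dominant, generically finite rational map $Y_R\dashrightarrow\cN$. For general $y\in Y$, let $E_y$ be the corresponding complex on $X$. Spreading out $c_2(E_y)$ gives a cycle $\widetilde\Lambda$ with $\widetilde\Lambda_*(y)=c_2(E_y)$.

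At a closed point of $\Sigma'_0$ and its image in $Y_0$, the spaces $\cN$ and $Y_R$ have the same complete local ring. Their henselizations are the algebraic closures of their local rings in it. These coincide, as one function field is algebraic over the other. So the two points have a common \'etale neighborhood $W$, on which the two divisors agree, as do their maps to $\Sym^2X_R$.

On the geometric generic fiber of $W$, the equality $\widetilde\Lambda_*(w)=c_2(E_w)$ holds at general points, hence at all points by specialization. On the divisor, $E_w$ is an extension of $U|_{X\times x}$ by $U|_{X\times x'}$, up to shift. This proves (iii).
\end{proof}

\section{Rational curves on the tenfold}\label{s3}

We first produce uniruled divisors, by the deformation method of Charles--Mongardi--Pacienza \cite{CMP}. It was applied to OG10 type by Bertini \cite{Ber}.

\begin{lemm}\label{uni}
Let $\beta$ be a primitive ample class of divisibility $1$ on a variety $Y$ of OG10 type. A very general deformation of $(Y,\beta)$ contains a uniruled divisor.
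\end{lemm}
\begin{proof}
By Onorati's description of the monodromy group \cite{On} and Eichler's criterion, the deformation class of $(Y,\beta)$ depends only on $q(\beta)$. Write $q(\beta)=2k-4$ with $k\ge3$. Choose $Y_1$ whose N\'eron--Severi group is the lattice with Gram matrix $\left(\begin{smallmatrix}-2&k\\k&-2\end{smallmatrix}\right)$, primitively embedded in a unimodular summand of $H^2$.

By \cite{MO}, among primitive classes of divisibility $1$, the wall divisors have square $-2$ or $-4$, and the reflections in prime exceptional divisors are those in the classes of square $-2$. So the movable cone of $Y_1$ is bounded by two prime exceptional divisors $E_1,E_2$. They span the lattice, whence $q(E_1,E_2)=k$. Since $q(E_1-E_2)\le-10$, the class $E_1+E_2$ lies on no wall. After changing the birational model it is ample, and $(Y_1,E_1+E_2)$ is a deformation of $(Y,\beta)$.

By \cite{M13}, $E_i$ is ruled over an $8$-dimensional base by curves $C_i$ of class $q(E_i,-)$. These are irreducible because this class is primitive. The symplectic form restricted to $E_i$ comes from the base, where it is generically nondegenerate. As $C_1\cdot E_2>0$, some component of $E_1\cap E_2$ dominates the first base. The form is generically nondegenerate on this component, so it dominates the second base as well. We get an $8$-dimensional family of stable maps $C_1\cup C_2$, in which both curves are general in their rulings.

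This family is a component of the space of stable maps. Otherwise it would lie in a larger component whose general curve is irreducible, because the deformations of each $C_i$ stay in its ruling. These irreducible curves would sweep out an irreducible set containing $E_1\cup E_2$, and $Y_1$ would be uniruled.

On a hyper-K\"ahler variety of dimension $2n$, a $(2n-2)$-dimensional component of the space of genus $0$ stable maps deforms along the whole Hodge locus of its class \cite[Section 3]{CMP}. The evaluation map remains generically finite, so the deformed curves sweep out a divisor.
\end{proof}

Return to $X$, and fix a $0$-cycle $o$ of degree $1$ on it. For $V$ smooth and projective, call $\Gamma\in CH^2(V\times X)$ \emph{primitive} if $\Gamma^*(o)=0$ and $\Gamma^*(h^3)=0$. Any $\Gamma$ can be made primitive by subtracting a cycle $a\times X+b\times h$. This does not change the classes $\Gamma_*(v)\in CH^2(X)$ for $v\in V$.

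\begin{lemm}\label{prim}
A primitive cycle $\Gamma$ with $\Gamma_*(v)=0$ for general $v\in V$ is zero.
\end{lemm}
\begin{proof}
By Bloch--Srinivas \cite{BS}, $\Gamma$ is supported on $D\times X$ for a divisor $D\subset V$. Since $H^1(X)=0$ and $\Pic(X)_\Q=\Q h$, it has the form $a\times X+b\times h$. Primitivity gives $a=b=0$.
\end{proof}

\begin{prop}\label{inv}
Let $Y$ be as in Proposition \ref{tenfold}, and let $\Gamma\in CH^2(Y\times X)$ be primitive. For each $k$, the function
\[
f(\mu)=\int_Ye^{\mu}\,\Gamma_{1}\cdots\Gamma_{k}\in CH(X^k),\qquad \mu\in\Q h_Y\oplus\Q\Sigma,
\]
is a polynomial in $q(\mu)$. Here $\Gamma_i$ is pulled back from $Y$ and the $i$-th copy of $X$.
\end{prop}
\begin{proof}
The discriminant group of $H^2(Y,\mathbb Z)$ has order $3$. So our plane contains infinitely many primitive ample classes $\beta$ of divisibility $1$. We show that for each of them,
\begin{equation}\label{rot}
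\int_Y\beta\,e^\mu\,\Gamma_1\cdots\Gamma_k=0\qquad\text{when }q(\mu,\beta)=0.
\end{equation}
Then the derivative of $f$ along the infinitesimal rotation of the plane vanishes on infinitely many lines. It therefore vanishes identically, which proves the proposition. As (\ref{rot}) is polynomial in $\mu$, we may assume $\mu$ integral.

Deform $(Y,\beta)$ over $\C[[t]]$ so that the geometric generic fiber $Y_\eta$ is very general. We use Lemma \ref{uni} and the properness of the space of stable maps. After a finite base change, they give an integral flat projective scheme $T$ over $\C[[t]]$ of relative dimension $8$, and a family $p:\mathcal C\to T$ of genus $0$ stable maps, such that $ev_*[\mathcal C_\eta]$ is a nonzero effective divisor. Since $Y_\eta$ has Picard number one, specialization gives $ev_*[\mathcal C_0]=c\beta$ with $c>0$. Replacing $T$ by an alteration, we may assume that $p$ has a section $s$.

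The relative Picard space of $p$ is \'etale over $T$. By proper base change, its section $ev^*\mu$ over $T_0$ extends to $T$. Represent the extension by a line bundle $\mu'$ on $\mathcal C$, trivial along $s$. Its degrees on the components of the fibers are computed by the flat transport of the cohomology class $\mu$. All curve classes on $Y_\eta$ are multiples of $q(\beta,-)$, so these degrees vanish over $T_\eta$. Thus $\mu'$ is trivial on $\mathcal C_\eta$, and $p_*(e^{\mu'}\cap[\mathcal C_\eta])=0$. On $\mathcal C_0$, the bundles $\mu'$ and $ev^*\mu$ differ by a pull-back from $T_0$. Specializing, we obtain
\begin{equation}\label{push}
p_*\bigl(e^{ev^*\mu}\cap[\mathcal C_0]\bigr)=0\quad\text{in }CH(T_0).
\end{equation}

The maps $ev$ and $ev\circ s\circ p$ send each point of $\mathcal C_0$ to rationally equivalent points of $Y$. By Lemma \ref{prim}, the two pull-backs of $\Gamma$ agree on a desingularization of each component of $\mathcal C_0$. When we compute $c$ times the left side of (\ref{rot}) on $\mathcal C_0$, we may therefore replace each $\Gamma_i$ by a class pulled back from $T_0\times X$. The projection formula and (\ref{push}) then give (\ref{rot}).
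\end{proof}

\section{Proof of Theorem \ref{fujiki}}\label{s4}

All the identities in Theorem \ref{fujiki} specialize. So it suffices to prove it for the fourfold $X$ of Section \ref{s2}, in each component of the moduli space. Put $d=q(h)$ and
\[
\lambda=\Lambda_*(o),\qquad L=\Lambda-\lambda_1-\lambda_2,\qquad \eta=\tfrac1{12}c_2(X)-\lambda .
\]
Then $L$ is symmetric of class $q^{-1}$, and $L_*(o)=0$. Also $l=c_2(X)-2\lambda$, and $\eta$ is homologically trivial. For $z\in CH(X)$ we write $LzL=\int_0L_{01}z_0L_{02}$.

\subsection{The terms of low order}

\begin{lemm}\label{low}
Theorem \ref{fujiki}{\rm (i)} holds for $k\le4$. There is a symmetric $\Theta\in CH^6(X\times X)$ with $L\circ\Theta\circ L=L$, and
\[
Lh^2L=dL+2h_1h_2,\qquad LlL=25L,\qquad L\lambda L=\tfrac52L.
\]
\end{lemm}
\begin{proof}
For $k\le2$, the cycle in (i) has codimension $\le0$ and is homologically trivial. Put $\kappa'=\kappa\,e^{(\lambda_1+\lambda_2)/2}$. By (\ref{ch}),
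\[
\kappa'=2-L+\Bigl(\tfrac1{12}L^2-\tfrac16\Delta-\tfrac13L(\lambda_1+\lambda_2)-\tfrac16(\lambda_1+\lambda_2)^2\Bigr)+\cdots.
\]
Equations (\ref{k2}) and (\ref{k4}) hold for $\kappa'$, with $\td$ replaced by $e^{-\lambda}\td$ and $e^{-2\lambda}\td$ respectively.

Let $\varpi_i$ be the projector which subtracts from a cycle the pull-back of its restriction to $o$ in the $i$-th factor. The term of lowest codimension in $\varpi_i\kappa'_{0i}$ is $-L_{0i}$. Applying $\varpi_1\varpi_2\varpi_3$ to (\ref{k4}) and taking codimension $2$ gives (i) for $k=3$. Applying $\varpi_1\varpi_2\varpi_3\varpi_4$ and taking codimension $4$ gives (i) for $k=4$.

We have $L_*(h^3)=3dh$ and $\deg h^4=3d^2$. Integrating the case $k=4$ against $h_3^3h_4^3$ gives the formula for $Lh^2L$. We can then take
\[
\Theta=\tfrac1d\Delta_*(h^2)-\tfrac2{9d^3}\,h_1^3h_2^3.
\]
Integrating instead against $\Theta_{34}$, and using $\deg(L\cdot\Theta)=23$, gives $LlL=25L$.

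Finally, apply $\varpi_1\varpi_2$ to (\ref{k2}) and take codimension $2$. Using (i) for $k\le3$, we get
\[
L\eta L+\tfrac13L+\tfrac23L\lambda L=2L.
\]
As $\eta=\frac1{12}l-\frac56\lambda$, this gives $L\lambda L=\frac52L$.
\end{proof}

\begin{lemm}\label{base}
One can choose $o$ so that $\eta=0$. Then $c_2(X)=\frac65l$ and $\lambda=\frac1{10}l$.
\end{lemm}
\begin{proof}
Write $c_2=c_2(X)$, and let $\kappa^{(i)}$ be the part of $\kappa$ of codimension $i$. Applying (\ref{k2}) to $o$ gives $\kappa_*(\xi)=-2\kappa_*(o)$, where
\[
\xi=\kappa_*(o)\td=2+\xi_2+\xi_4,\qquad \xi_2=\tfrac16c_2-\lambda.
\]
We compute the codimension $2$ part modulo $L_*CH_0(X)+\Q\lambda$. Modulo this subspace we have $l\equiv c_2$. The terms $\kappa_*(o)$ and $\kappa^{(2)}_*(\xi_4)$ contribute nothing.

Note that $(L^2)_*(z)=(LzL)|_\Delta$, and that Lemma \ref{low} gives $L\xi_2L=\frac52L$ and $(L^3)_*(1)=0$. Therefore
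\[
\kappa^{(4)}_*(\xi_2)\equiv\bigl(\tfrac1{12}\cdot\tfrac52-\tfrac16\cdot\tfrac16\bigr)c_2,\qquad
2\kappa^{(6)}_*(1)\equiv\tfrac2{360}\bigl(3-3\cdot\tfrac52\bigr)c_2.
\]
The sum is $\frac7{45}c_2$. Hence $c_2\in L_*CH_0(X)+\Q\lambda$.

Taking cohomology classes shows that $\eta=L_*(z)$ for a $0$-cycle $z$. We may assume $\deg z=0$, as $L_*(o)=0$. Replacing $o$ by $o+z$ replaces $\lambda$ by $\lambda+\eta$.
\end{proof}

We fix this choice of $o$. Theorem \ref{fujiki}(ii) is now proved.

\subsection{The differential equation}

Put $P=L-h_1h_2/d$. It is primitive, and Lemma \ref{low} gives $Ph^2P=dP$. So $P\circ\Delta_*(h^2/d)$ is a projector. It defines a Chow motive of dimension $22$, which carries a nondegenerate symmetric form.

The space $\prod_kCH(X^k)^{\mathfrak S_k}$ is a commutative ring under the symmetrized external product. Let $\mathcal A$ be the subring of cycles fixed by this projector in each factor. We regard a cycle on $X^k$ as a polynomial function of degree $k$ on a quadratic space of dimension $22$, the quadratic form being $P$. Contracting two factors against $\Delta_*(h^2/d)$ defines the scalar product of two gradients and the Laplacian. They obey the usual rules, which are identities valid in any rigid $\Q$-linear tensor category.

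Adjoin a variable $x$ of degree $1$, and put $u=dx^2$ and $Q=u+P$. Including the terms $\frac1d\partial_xf\,\partial_xg$ and $\frac1d\partial_x^2f$, we obtain operations $\nabla f\cdot\nabla g$ and $\nabla^2f$. They satisfy
\[
\nabla Q\cdot\nabla f=2\deg(f)f\quad(f\text{ homogeneous}),\qquad \nabla^2Q=46.
\]
Consider the series
\[
Z=\int_Xe^{xh+P}:=\sum_k\frac1{k!}\int_0e^{xh_0}P_{01}\cdots P_{0k}\ \in\mathcal A[x].
\]
It has degree at most $4$ in $x$. Since $L=P+h_1h_2/d$, Theorem \ref{fujiki}(i) is equivalent to $Z=Q^2/8$. By Lemma \ref{low}, this equality holds in degrees $\le4$.

\begin{prop}\label{pde}
The series $Z$ is even in $x$, and
\begin{equation}\label{eq}
\nabla Z\cdot\nabla Z+\tfrac15Z\,\nabla^2Z=18\,Z\,\partial_uZ.
\end{equation}
\end{prop}
\begin{proof}
Let $\widetilde P\in CH^2(Y\times X)$ be the primitive cycle with $\widetilde P_*(y)=\widetilde\Lambda_*(y)-2\lambda$. By Proposition \ref{tenfold}(iii) and Lemma \ref{prim}, $j^*\widetilde P$ is the sum of the pull-backs of $P$ by the two components of $\varphi$. Put
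\[
\mathcal Z(x,s)=\int_Ye^{xh_Y+s\Sigma+\widetilde P},
\]
with the same convention as for $Z$. Let $\gamma_1,\gamma_2$ be the pull-backs of $xh+P$ from the two factors of $X\times X$. By Proposition \ref{tenfold}(i) and (ii),
\[
\partial_s\mathcal Z=\frac12\int_{\widehat\Sigma}j^*e^{xh_Y+s\Sigma+\widetilde P}
=-sZ^2+\frac23s^3\int_{X\times X}\Lambda\,e^{\gamma_1+\gamma_2}+O(s^4).
\]

By Proposition \ref{inv}, $\mathcal Z$ is a function of $u-\epsilon s^2$ for a constant $\epsilon$. Comparing the coefficients of $s$ and $s^3$ shows that $Z^2$ is even in $x$, and that
\begin{equation}\label{eq2}
\int_{X\times X}\Lambda\,e^{\gamma_1+\gamma_2}=\tfrac32\epsilon\,\partial_u(Z^2).
\end{equation}
If the odd part of $Z$ had a nonzero term $f$ of lowest degree, we would get $Q^2f=0$. But $Q$ is not a zero divisor, as its leading coefficient in $x$ is $d$. So $Z$ is even.

By Lemma \ref{base}, $\Lambda=L+\frac1{10}(l_1+l_2)$. Since $Ph^2P=dP$, we have
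\[
\int_{X\times X}L\,e^{\gamma_1+\gamma_2}=\nabla Z\cdot\nabla Z,\qquad \int_Xl\,e^{xh+P}=\nabla^2Z.
\]
So the left sides of (\ref{eq2}) and (\ref{eq}) agree. Finally $\nabla Q^2\cdot\nabla Q^2=16Q^3$ and $\nabla^2Q^2=100Q$, so the terms of degree $6$ give $3\epsilon=18$.
\end{proof}

The value $\epsilon=6$ agrees with the known square $q(\Sigma)=-6$.

\begin{proof}[Proof of Theorem \ref{fujiki}{\rm (i)}]
Suppose that $8Z-Q^2\neq0$, and let $f$ be its term of lowest degree $k$. Then $k\ge5$. Take the terms of degree $k+2$ in (\ref{eq}) and divide by $Q$. This gives
\[
(8k-16)f+\tfrac15Q\,\nabla^2f-18\,Q\,\partial_uf=0.
\]
As $f$ is even and of degree at most $4$ in $x$, we can write $f=g_0+Qg_1+Q^2g_2$ with $g_i\in\mathcal A$. Let $i$ be minimal with $g_i\ne0$. We have
\[
\nabla^2(Q^ig_i)=2i(21-2i+2k)\,Q^{i-1}g_i+Q^i\,\nabla^2g_i.
\]
Modulo $Q^{i+1}$, the equation therefore reads
\[
\Bigl(8k-16+\tfrac25i(21-2i+2k)-18i\Bigr)Q^ig_i=0.
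\]
For $i=0,1,2$ the coefficient is $8(k-2)$, $\frac{44}5(k-3)$ and $\frac{48}5(k-4)$ respectively. None of these vanishes, so $g_i=0$, a contradiction.
\end{proof}

\subsection{The diagonal}

The next lemma holds on any projective fourfold of $K3^{[2]}$ type with a symmetric cycle $L$ of class $q^{-1}$ satisfying Theorem \ref{fujiki}(i). Give weight $1$ to each $L_{0i}$ and to each divisor on the factor $0$, and weight $2$ to $l_0$.

\begin{lemm}\label{wick}
If $m$ is a monomial in these classes, then $\int_0m=0$ unless $m$ has weight $4$. In weight $4$, $\int_0m$ is a polynomial in the $L_{ij}$, the $l_i$, and the pull-backs of the divisors occurring in $m$.
\end{lemm}
\begin{proof}
The construction of $\Theta$ in Lemma \ref{low} uses only (i). The class $l_0$ is obtained by integrating $L_{0a}L_{0b}$ against $\Theta_{ab}$. A divisor $D$ equals $L_*(Dl/25)$, since this holds in cohomology. Repeated factors $L_{0i}$ are obtained by restriction to diagonals. Apply these operations to (i).
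\end{proof}

\begin{proof}[Proof of Theorem \ref{fujiki}{\rm (iii)}]
Let $\Delta'$ be the right side of (\ref{quad}). Its cohomology class is $[\Delta]$, by the Fujiki relation and $H^4=\Sym^2H^2$ (see \cite{SV}). Let $\mathcal B$ be the span of the cycles
\[
1,\quad L,\ l_1,\ l_2,\quad L^2,\ Ll_1,\ Ll_2,\ l_1^2,\ l_1l_2,\ l_2^2.
\]
Their cohomology classes are independent. By Lemma \ref{wick}, composition with $\Delta'$ on either side preserves $\mathcal B$, so it is the identity on $\mathcal B$. Hence $\pi=\Delta-\Delta'$ is a projector which annihilates $\mathcal B$ on both sides.

By (\ref{ch}) and Lemma \ref{base}, the cycles $\kappa^{(0)}$, $\kappa^{(2)}$ and $\kappa^{(4)}+\frac16\Delta$ lie in $\mathcal B$. Compose the codimension $4$ part of (\ref{k2}) with $\pi$ on both sides. On the left only $\kappa^{(4)}\circ\kappa^{(4)}$ survives, and we get $\frac1{36}\pi=\frac13\pi$. Thus $\pi=0$.
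\end{proof}

\section{Consequences for the Chow ring}\label{s5}

Now $X$ is any projective fourfold of $K3^{[2]}$ type, with $L$ as in Theorem \ref{fujiki}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi^0,\pi^2,\pi^4,\pi^6,\pi^8$ be the five terms of (\ref{quad}), in the order written. They lift the K\"unneth projectors. Their compositions lie in $\mathcal B$, which injects into cohomology, so they are orthogonal projectors.

The projector $\pi^i$ has weight $i/2$ in the target variable and weight $4-i/2$ in the source variable. So $\pi^k\circ\delta\circ(\pi^i\otimes\pi^j)$ is the integral of a polynomial of weight $4+(i+j-k)/2$. By Lemma \ref{wick}, it vanishes for $k\ne i+j$. This proves Conjecture \ref{cMCK} for $X$.

The odd Chern classes of $X$ vanish. We have $c_2(X)=\frac65l$, and $c_4(X)=\Delta|_\Delta$ is a multiple of $l^2$ by (\ref{quad}). So let $z$ be a homologically trivial polynomial in $l$ and in divisors. By (\ref{quad}), to prove that $z=0$ it suffices to show that
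\[
\int_0z_0\,l_0^c\,L_{01}\cdots L_{0a}=0\qquad\text{for }a\le2\text{ and }c\ge0.
\]
These cycles are homologically trivial. By Lemma \ref{wick}, for $a=0$ the cycle is a number and for $a=1$ it is a divisor class, so it vanishes. For $a=2$ it has the form $rL+w$, with $r\in\Q$ and $w\in\Pic(X)_\Q\otimes\Pic(X)_\Q$. As $H^{2,0}(X)\neq0$, the class $q^{-1}$ does not lie in this tensor product. Hence $r=0$, and then $w=0$. This proves Conjecture \ref{cBV} for $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moddiag}]
By definition, the modified diagonal is $\int_0\prod_{i=1}^5(\Delta-\pi^8)_{0i}$. By (\ref{quad}), every term of $\Delta-\pi^8$ has weight at least $1$ in the source variable. Lemma \ref{wick} gives the result.
\end{proof}

Our argument does not reach $K3^{[n]}$ type for $n>2$. The moduli space with Mukai vector $2(1,0,1-n)$ then has no symplectic resolution \cite{KLS}, and the second divisor class used in Proposition \ref{inv} is missing. We end with the resulting problem.

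\begin{question}
Let $n>2$. Does a very general polarized variety of $K3^{[n]}$ type satisfy the Fujiki relation modulo rational equivalence, for a cycle $L$ obtained from Markman's sheaf?
\end{question}

\end{document}
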